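\documentclass{amsart}
\usepackage{amsthm,amssymb,amsfonts}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ep}{\epsilon}
\newcommand{\al}{\alpha}
\newcommand{\dt}{\delta}
\newcommand{\tB}{\widetilde{B}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sur}{Sur}
\DeclareMathOperator{\Rel}{Rel}
\DeclareMathOperator{\cok}{cok}
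\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Universality for determinantal hypertrees]{Cohen--Lenstra universality for determinantal hypertrees in expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Cohen--Lenstra law is universal for determinantal measures. In any sequence of spectral and coboundary expanders of fixed dimension and nearly regular polynomial degree, the $p$-Sylow subgroup of the homology of the determinantal spanning hypertree converges to the Cohen--Lenstra distribution for every prime $p$ above an explicit bound. No symmetry is assumed. The result applies to spherical buildings, and to all complexes whose minimum degree exceeds by $\ep n$ the threshold for containing a spanning hypertree. In dimension two the latter statement holds for every odd prime and contains the odd case of the Kahle--Newman conjecture, recently proved by Jung. All of this follows from one theorem on determinantal samples of the rows of a deterministic sparse matrix.
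\end{abstract}

\maketitle

\section{Introduction}\label{Sec1}

Let $r\ge2$ and let $\Delta$ be a finite pure $r$-dimensional simplicial complex with $H_{r-1}(\Delta,\bQ)=0$. A \textit{spanning hypertree} of $\Delta$ is a subcomplex $T$ that contains the $(r-1)$-skeleton and satisfies $H_r(T,\bQ)=H_{r-1}(T,\bQ)=0$. The \textit{determinantal hypertree} $T(\Delta)$ is the random spanning hypertree with
$$
\bP(T(\Delta)=T)\ \propto\ |H_{r-1}(T)|^2 .
$$
These weights come from Kalai's enumeration formula for the complete complex \cite{Kal83}. The measure on a general complex is due to Lyons \cite{Lyo09}.

Let $\cP$ be a finite set of primes. We say that random finite abelian groups $\Gamma_n$ \textit{converge to CL at $\cP$} if
$$
\lim_{n\to\infty}\bP\Big(\bigoplus_{p\in\cP}(\Gamma_n)_p\cong G\Big)=\frac1{|\Aut(G)|}\prod_{p\in\cP}\prod_{i=1}^\infty(1-p^{-i})
$$
for every finite abelian group $G$ whose order has all its prime divisors in $\cP$. Kahle and Newman \cite{KN22} conjectured this behavior for the first homology of the determinantal hypertree of the complete $2$-complex. M\'esz\'aros \cite{Mes24} showed that it fails at $p=2$. He also proved it, for $p\ge5$, in a model of determinantal matrices with three entries per row \cite{Mes23}, and Lee and Yu \cite{LY25} extended that model to longer rows and to all primes. Jung \cite{Jun26} has now proved the conjecture for every odd prime.

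Each of these proofs works with one explicit host that is invariant under a full symmetric group. This leaves open whether the Cohen--Lenstra law comes from those hosts or from determinantal sampling itself, as it comes from independence alone in Wood's theorem \cite{Woo19}. For general complexes of high degree, the local limit of $T(\Delta)$ was found by Nachmias and Peled \cite{NP25}, and the exponential growth rate of its torsion by M\'esz\'aros and Peled \cite{MP26}. Neither determines the Sylow subgroups. We show that expansion of the host is enough.

\begin{thm}\label{thm:hdx}
Fix $r\ge2$, $\al>0$ and $\kappa\ge1$. Let $\Delta_n$ be pure $r$-dimensional complexes with $N=N_n\to\infty$ faces of dimension $r-1$. Assume the following:
\begin{enumerate}
\item every $(r-1)$-face lies in at least $D$ and at most $\kappa D$ faces of dimension $r$, where $D=D_n\ge N^\al/\kappa$;
\item $\Delta_n$ and its links of positive dimension are connected, and the second largest eigenvalues of the simple random walks on the one-dimensional links are uniformly at most $o(1)$;
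\item for every $p\in\cP$, the coboundary of a cochain $x\in C^{r-1}(\Delta_n,\bF_p)$ is nonzero on at least $D/\kappa$ times as many faces as the Hamming distance from $x$ to the coboundaries;
\item every $p\in\cP$ satisfies $p>(r+1)^{2/\al}$; or else $r=2$, $\al>1/3$ and $2\notin\cP$.
\end{enumerate}
Then $H_{r-1}(T(\Delta_n))$ converges to CL at $\cP$.
\end{thm}

\begin{cor}\label{cor:building}
Let $\Delta_q$ be the complex of flags of proper nonzero subspaces of $\bF_q^{r+2}$. As $q\to\infty$, the group $H_{r-1}(T(\Delta_q))$ converges to CL at every finite set of primes greater than $(r+1)^{(r+1)(r+2)}$.
\end{cor}

For dense complexes a degree condition suffices.

\begin{thm}\label{thm:dirac}
Fix $r\ge2$ and $\ep>0$. Let $\Delta_n$ be any $r$-dimensional complex on $n$ vertices in which every set of $r$ vertices lies in at least $(\frac r{r+1}+\ep)n$ faces of dimension $r$. Then $H_{r-1}(T(\Delta_n))$ converges to CL at every finite set of primes greater than $(r+1)^{2r}$. If $r=2$, it converges to CL at every finite set of odd primes.
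\end{thm}

The constant $\frac r{r+1}$ is best possible. Indeed, split the vertices into $r+1$ nearly equal parts and delete from the complete complex the $r$-faces that meet every part. The resulting complex retracts onto the boundary of an $r$-simplex, so it has no spanning hypertree. By \cite{Mes24}, the prime $2$ must be excluded when $r=2$. Our other bounds on $p$ are not meant to be sharp, and we do not determine the limit at the excluded primes.

Both theorems come from a result on matrices. Fix $k\ge3$. Let $B=B_n$ be a matrix with $N=N_n\to\infty$ columns and with rows $b_e$ $(e\in E)$, each having $k$ entries equal to $\pm1$ and all other entries zero. We write $j\in e$ if $b_{ej}\ne0$. Give the rows weights $w_e>0$, and put $w(S)=\sum_{e\in S}w_e$ and $d_j=\sum_{e\ni j}w_e$. Let $L\subset\Z^N$ be the lattice generated by the rows, $R$ its rank, and $L_Y$ the lattice generated by the rows in $Y\subset E$. Let $X$ be the random set of $R$ linearly independent rows with
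$$
\bP(X=Y)\ \propto\ [L:L_Y]^2\prod_{e\in Y}w_e,\qquad\text{and put}\quad\Gamma_n=L/L_X .
$$
When $L=\Z^N$, the group $\Gamma_n$ is the cokernel of the square submatrix $B[X]$. For an abelian group $G$ and $x\in G^N$, put
$$
x(e)=\sum_jb_{ej}x_j,\qquad S(x)=\{e\in E:x(e)\ne0\}.
$$
We use the following hypotheses, with fixed $\al>0$ and $\kappa\ge1$.
\begin{enumerate}
\item[(H1)] $1\le d_j\le\kappa$ for all $j$, and $\sum_{e\ni i,j}w_e\le\kappa N^{-\al}$ for all $i\ne j$.
\item[(H2)] The nonzero eigenvalues of $B^T\diag(w)B$ are at least $1/\kappa$.
\item[(H3)] For every $\ep>0$ there is $\dt>0$ such that, for large $n$ and every set $V$ of columns:
(a) if $|V|\le\dt N$, the rows with all their columns in $V$ have total weight at most $\ep|V|$;
(b) if $\ep N\le|V|\le(1-\ep)N$, the rows meeting both $V$ and its complement have total weight at least $\dt N$.
\end{enumerate}
We call a prime $p$ \textit{admissible} if it satisfies the next two conditions.
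\begin{enumerate}
\item[(H4)] $\Z^N/L$ has no $p$-torsion, and $w(S(x))\ge\dist(x,\ker(B\bmod p))/\kappa$ for all $x\in\bF_p^N$.
\item[(H5)] Either $p>k^{2/\al}$, or we are in the \textit{triangular case}: $B$ is the triangle--edge coboundary matrix of a $2$-complex, $\al>1/3$, and $p$ is odd.
\end{enumerate}

\begin{thm}\label{thm:matrix}
Assume (H1)--(H3). Then $\Gamma_n$ converges to CL at every finite set of admissible primes.
\end{thm}

Wood \cite[Theorem 3.1 and Lemma 3.2]{Woo19} proved that $\Gamma_n$ converges to CL at $\cP$ if $\bE(\#\Sur(\Gamma_n,G))\to1$ for every finite abelian group $G$ whose order has all its prime divisors in $\cP$. So Theorem \ref{thm:matrix} is a consequence of the following.

\begin{thm}\label{thm:moment}
Assume (H1)--(H3), and let $G$ be a finite abelian group whose order has only admissible prime divisors. Then
$$
\lim_{n\to\infty}\bE(\#\Sur(\Gamma_n,G))=1 .
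$$
\end{thm}

Without symmetry we cannot evaluate the main term directly. Instead we replace the homogeneous equations $x(e)=0$ $(e\in X)$ by equations whose right-hand side has about a constant number of random nonzero entries. The MacWilliams identity computes the expected number of solutions when that constant is large. As a function of the constant, the contribution of the equidistributed solutions is asymptotic to a polynomial with nonnegative coefficients. This polynomial stays bounded, so it is asymptotically constant, and its value at zero is the main term.

Several ingredients have earlier counterparts. Comparing the determinantal measure with independent local choices is the idea behind the entropy bounds of \cite{Mes23,Mes25,LY25} and the coupling of \cite{MP26}. Lemma \ref{lem:profile} is a sampling argument in the spirit of \cite{CD16}, and it takes the place of the graphons of \cite{Mes25,Jun26}. For the complete $2$-complex, Jung \cite{Jun26} also isolates cocycles of small support and short relations, and he uses a generating function equivalent to Lemma \ref{lem:mac}. Lemma \ref{lem:triangle} is due to M\'esz\'aros \cite{Mes26}.

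Section \ref{Sec2} contains the basic identities and estimates. In Section \ref{Sec3} we show that every relevant homomorphism is either sparse or equidistributed. Sparse homomorphisms are excluded in Section \ref{Sec4}, and short relations among the rows in Section \ref{Sec5}. Theorem \ref{thm:moment} is proved in Section \ref{Sec6}, and the results on complexes in Section \ref{Sec7}.

\section{Decomposition of the moments and comparison with a product measure}\label{Sec2}

Until the end of Section \ref{Sec6} we assume (H1)--(H3), and $G$ is a nontrivial group as in Theorem \ref{thm:moment}, of order $g$. All statements are for sufficiently large $n$. Positive constants $c,C$ may change from line to line. We write $o(u)$ for $u$ times a quantity that tends to $0$ as $n\to\infty$, uniformly in $u$ and in all vectors and tests involved, when the other parameters are fixed.

By (H4), every homomorphism $L\to G$ has the form $b_e\mapsto x(e)$ with $x\in G^N$. It factors through $\Gamma_n$ exactly when $X\cap S(x)=\emptyset$. For $0\le s\le1$ put
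\begin{equation}\label{eq:F}
t=\frac{1-s}{1+(g-1)s},\qquad F_x(s)=\frac{\bE\,s^{|X\cap S(x)|}}{(1+(g-1)s)^R}.
\end{equation}
A \textit{$t$-noise} is a random vector $\xi\in G^X$ with independent entries, each equal to $0$ with probability $t$ and otherwise resampled uniformly from $G$. Then $F_x(s)$ is the probability that $x$ \textit{solves} $\xi$, meaning that $x(e)=\xi_e$ for all $e\in X$. Let
$$
\Rel(X)=\Big\{y\in\hat G^X:\sum_{e\in X}b_{ej}y_e=0\text{ for all }j\Big\},
$$
where the dual group $\hat G$ is written additively, and let $|y|$ be the size of the support of $y$.

\begin{lem}[MacWilliams identity]\label{lem:mac}
We have $\#\Rel(X)=\#\Hom(\Gamma_n,G)$ and
$$
\sum_{x\in\Hom(L,G)}F_x(s)=\bE\sum_{y\in\Rel(X)}t^{|y|}.
$$
\end{lem}

\begin{proof}
For $a\in G$ we have $s^{1[a\ne0]}/(1+(g-1)s)=g^{-1}\sum_{\chi\in\hat G}t^{1[\chi\text{ nontrivial}]}\chi(a)$. Fix $X$, take $a=x(e)$, multiply over $e\in X$, and sum over the $g^R$ homomorphisms $x$. Orthogonality of characters gives the identity for this $X$. The case $s=0$ is the first assertion.
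\end{proof}

Put $\tB=\diag(w)^{1/2}B\diag(d)^{-1/2}$ and $Q=\tB^T\tB$. The matrix $Q$ has unit diagonal, and its nonzero eigenvalues lie in $[\kappa^{-2},k]$. By (H1), each column of $Q-I$ has squared norm $O(N^{-\al})$. In particular $R=N-o(N)$. By the Cauchy--Binet formula, $X$ is determinantal with kernel $K=\tB Q^+\tB^T$, the projection onto the column space of $\tB$. Hadamard's inequality gives
\begin{equation}\label{eq:had}
\bP(Y\subset X)\le\prod_{e\in Y}K_{ee}\le\prod_{e\in Y}(k\kappa^2w_e).
\end{equation}
For $S\subset E$, let $\lambda_1,\dots,\lambda_R\in[0,1]$ be the eigenvalues of the compression of $\diag(1_S)$ to this column space. Again by Cauchy--Binet,
\begin{equation}\label{eq:gf}
\bE\,s^{|X\cap S|}=\prod_{i=1}^R(1-\lambda_i+s\lambda_i).
\end{equation}
We compare the $\lambda_i$ with the numbers $\sigma_j=d_j^{-1}\sum_{e\in S,\,e\ni j}w_e$.

\begin{lem}\label{lem:spec}
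If $\psi\in C^2[0,1]$ and $\psi(0)=0$, then $\sum_i\psi(\lambda_i)=\sum_j\psi(\sigma_j)+o(w(S))$.
\end{lem}

\begin{proof}
Extend $\psi$ to a $C^2$ function on $[0,k]$. The nonzero $\lambda_i$ are the nonzero eigenvalues of $\tB_SQ^+\tB_S^T$, where $\tB_S$ consists of the rows in $S$. A row $\tilde b_e$ lies in the range of $Q$, so
$$
\|(Q^+-I)\tilde b_e\|^2\le\kappa^4\|(Q-I)\tilde b_e\|^2=O(w_eN^{-\al}).
$$
Hence $\tB_S(Q^+-I)\tB_S^T$ has trace norm $O(N^{-\al/2}w(S))$. By Lidskii's inequality, $\sum_i\psi(\lambda_i)=\Tr\psi(\tB_S^T\tB_S)+o(w(S))$.

For a symmetric matrix $A$, the spectral measure at the $j$th basis vector has mean $A_{jj}$ and variance $\sum_{i\ne j}A_{ij}^2$. Taylor's formula therefore gives
\begin{equation}\label{eq:taylor}
\Big|\Tr\psi(A)-\sum_j\psi(A_{jj})\Big|\le\|\psi''\|_\infty\sum_{i\ne j}A_{ij}^2 .
\end{equation}
For $A=\tB_S^T\tB_S$ the diagonal entries are the $\sigma_j$, and the sum on the right is $O(N^{-\al}w(S))$.
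\end{proof}

Let $x\in G^N$ have support $U$ of size $u$, and take $S=S(x)$ from now on. A row $e\ni j$ \textit{proposes} the value $x_j-b_{ej}x(e)$ at $j$. This is the value of $x_j$ that would make $x(e)$ vanish, and it depends only on the other $k-1$ coordinates of $x$ in $e$. Choose $e\ni j$ with probability $w_e/d_j$. Let $\mu_j=\mu_j^x$ be the law of its proposal, and let $\rho_j$ be the probability that $e$ meets $U\setminus\{j\}$. Then
\begin{equation}\label{eq:basic}
\mu_j(x_j)=1-\sigma_j,\qquad\mu_j(G\setminus\{0\})\le\rho_j,\qquad\sum_j\rho_j\le k\kappa u,\qquad w(S(x))\le\kappa u .
\end{equation}

\begin{lem}\label{lem:light}
Fix $0<\eta<1$ and $0<\gamma\le1/8$. Let $J\subset U$ satisfy $\rho_j\le2\gamma$ for all $j\in J$. Let $M$ be the submatrix of $\tB_{E\setminus S}^T\tB_{E\setminus S}$ on $J\times J$. Then
$$
\bP(X\cap S(x)=\emptyset)\le e^{4\gamma u+o(u)}\det(M)\prod_{j\notin J}(1-\sigma_j+\eta\sigma_j).
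$$
\end{lem}

\begin{proof}
Let $\tau_1\le\tau_2\le\cdots$ be the numbers $1-\lambda_i$, and put $f(\tau)=\tau/(\eta+(1-\eta)\tau)$. By \eqref{eq:gf} and Lemma \ref{lem:spec},
$$
\bP(X\cap S=\emptyset)=\prod_i(1-\lambda_i+\eta\lambda_i)\prod_if(\tau_i)\le e^{o(u)}\prod_j(1-\sigma_j+\eta\sigma_j)\prod_{i\le|J|}f(\tau_i).
$$
The rows with only one column in $J$ show that $Q_{J,J}\succeq(1-2\gamma)I$. By the min-max principle, $\tau_i$ is at most $(1-2\gamma)^{-1}$ times the $i$th smallest eigenvalue of $M$, for $i\le|J|$. Since $f$ is increasing and concave on $[0,\infty)$, the last product is at most $e^{4\gamma u}\det(M)/\det(\eta I+(1-\eta)M)$. Finally $M_{jj}=1-\sigma_j$, so \eqref{eq:taylor} shows that the denominator is $e^{o(u)}\prod_{j\in J}(1-\sigma_j+\eta\sigma_j)$.
\end{proof}

The next lemma says that local averages such as $\mu_j$ and $\rho_j$ carry very little information.

\begin{lem}\label{lem:profile}
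Fix $\zeta,A>0$ and a finite set $\Sigma$ with a distinguished blank symbol. For $j\in e$ let $\Phi_{e,j}:\Sigma^{e\setminus\{j\}}\to\bC$ be bounded by $1$, and put $\Phi_j(y)=d_j^{-1}\sum_{e\ni j}w_e\Phi_{e,j}(y)$. The vectors $y\in\Sigma^N$ with at most $Au$ nonblank entries can be split into $e^{o(u)}$ classes, on each of which every $\Phi_j$ varies by at most $\zeta$.
\end{lem}

\begin{proof}
By inclusion--exclusion, $\Phi_{e,j}=\sum_{I\subset e\setminus\{j\}}\Phi_{e,j,I}$, where $\Phi_{e,j,I}$ is bounded by $2^k$, depends only on the entries in $I$, and vanishes if one of them is blank. Obtain $y'$ from $y$ by keeping each nonblank entry independently with probability $\beta=N^{-\al/(4k)}$ and blanking it otherwise. Then
$$
\hat\Phi_j=d_j^{-1}\sum_{e\ni j}w_e\sum_I\beta^{-|I|}\Phi_{e,j,I}(y')
$$
has mean $\Phi_j(y)$. The terms of two rows are independent unless the rows share a nonblank column $i\ne j$. Hence
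$$
\sum_j\operatorname{Var}\hat\Phi_j\le C\beta^{-2k}\sum_{i\text{ nonblank}}\ \sum_{j\ne i}\Big(\sum_{e\ni i,j}w_e\Big)^2\le CN^{-\al/2}u .
$$
By Chebyshev's inequality there is an outcome with at most $C\beta u$ kept entries and at most $C\beta u$ indices $j$ for which $|\hat\Phi_j-\Phi_j(y)|>\zeta/2$. Record $y'$, these indices, and the values $\Phi_j(y)$ at them up to an error $\zeta/2$. There are at most $(CN)^{C\beta u}=e^{o(u)}$ possible records, and they define the classes.
\end{proof}

\begin{defn}
We call $x$ \textit{$\ep$-sparse} if $w(S(x))\le\ep N$. For a nontrivial character $\chi$ of $G$, let $\chi x=(\chi(x_j))_j$, a vector with entries in the group $\chi(G)$, and let $m_j=\sum_a\mu_j(a)\chi(a)$. We call $\chi x$ \textit{$\ep$-diffuse} if $\sum_j|m_j|\le\ep N$.

A \textit{test} is a family $h$ of functions $h_j:G\to[-1,1]$ with $h_j(0)=0$. Put $\mu_j^t=t\mu_j+(1-t)/g$ and
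$$
T_h^t(x)=\sum_j\Big(h_j(x_j)-\sum_a\mu_j^t(a)h_j(a)\Big).
$$
\end{defn}

Being sparse or diffuse depends only on the induced homomorphism on $L$. Put $\ep_0=1/(10k)$. Since $|m_j|\ge1-2\sigma_j$, where $\sigma_j$ is computed for $S(\chi x)$, we have
\begin{equation}\label{eq:gap}
\text{if $\ep\le\ep_0$ and $\chi x$ is $2\ep$-sparse, then $\chi x$ is not $\ep$-diffuse.}
\end{equation}

\begin{lem}\label{lem:test}
Fix $\ep>0$ and $0\le t<1$. There are $\theta,\dt\in(0,1)$ and families $\cH_u$ of at most $2ge^{o(u)}$ tests with the following properties, where $\chi$ is any nontrivial character.
\begin{enumerate}
\item If $1\le u=|\supp x|\le\dt N$ and $w(S(x))\ge\ep u$, then $T_h^1(x)\ge\theta u$ for some $h\in\cH_u$.
\item If $\chi x$ is neither $\ep$-sparse nor $\ep$-diffuse, then $T_h^1(x)\ge\theta N$ for some $h\in\cH_N$.
\item If $\chi x$ is not $\ep$-diffuse, then $T_h^t(x)\ge\theta N$ for some $h\in\cH_N$.
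\end{enumerate}
\end{lem}

\begin{proof}
We treat the three parts together, setting $t=1$ in (1) and (2), and $u=N$ in (2) and (3). For $a\in\bC$ write $a^{[1]}=a$ and $a^{[-1]}=\bar a$. Define a symmetric $\bR$-multilinear form on $\bC^N$ by
$$
\Lambda(f_1,\dots,f_k)=\frac1{(k-1)!}\sum_ew_e\sum_{(j_1,\dots,j_k)}\re\prod_{i=1}^kf_i(j_i)^{[b_{ej_i}]},
$$
where the inner sum runs over the orderings of the columns of $e$. Let $z=\chi x$. The definition of a proposal gives
\begin{equation}\label{eq:Lambda}
\Lambda(f,z,\dots,z)=\sum_jd_j\re(f_j\overline{m_j}).
\end{equation}
Put $C_0=4k\kappa$ and $\mathcal D=\{f:\|f\|_\infty\le1,\ \|f-1\|_1\le C_0u\}$. Let $\phi_j=m_j/|m_j|$, with $\phi_j=1$ if $m_j=0$. By \eqref{eq:basic}, the vectors $z$, $tm$ and $\phi$ lie in $\mathcal D$, and $\|z-tm\|_1\le C_0u$.

For $f_2,\dots,f_k\in\mathcal D$ we can write
$$
\Lambda(z-tm,f_2,\dots,f_k)=\sum_jd_j\re\big((z_j-tm_j)\psi_j\big),
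$$
where $|\psi_j|\le1$ and $\psi_j$ is a local average of the $f_i$ of the kind in Lemma \ref{lem:profile}. Round the entries of the $f_i$ to a finite $\zeta$-net of the unit disc, rounding those within $\zeta$ of $1$ to $1$, which serves as the blank. The lemma gives $e^{o(u)}$ vectors $\hat\psi$ with $\|\hat\psi\|_\infty\le1$ such that every possible $\psi$ is within $k\zeta$ of one of them in the supremum norm. Let $\cH_u$ consist of the tests
$$
h_j(a)=\pm\frac{d_j}{2\kappa}\re\big((\chi(a)-1)\hat\psi_j\big),
$$
for all $\hat\psi$ and all nontrivial $\chi$. Let $\ep_1>0$ be small, and choose $\zeta$ and $\theta$ small in terms of $\ep_1$. If $T_h^t(x)<\theta u$ for all $h\in\cH_u$, then
\begin{equation}\label{eq:disc}
|\Lambda(z-tm,f_2,\dots,f_k)|\le\ep_1u\qquad(f_2,\dots,f_k\in\mathcal D)
\end{equation}
for every nontrivial $\chi$. It remains to show that \eqref{eq:disc} contradicts the hypothesis of each part.

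In $\Lambda(\phi,z,\dots,z)$, replace the copies of $z$ by $tm$ one at a time. By \eqref{eq:Lambda} and \eqref{eq:disc},
\begin{equation}\label{eq:meanfield}
\sum_ew_e\sum_{j\in e}|m_j|\le t\sum_ew_e\sum_{j\in e}\prod_{i\in e\setminus\{j\}}|m_i|+k\ep_1u .
\end{equation}
For each row, $\sum_j\prod_{i\ne j}|m_i|\le\sum_j|m_j|$. So $(1-t)\sum_j|m_j|\le k\ep_1N$ in case (3), which proves (3).

Now let $t=1$. Order the columns of a row cyclically, so that one with the largest $|m_j|$ is followed by one with the smallest. Since $k\ge3$, the product over $i\ne j$ is at most the product over the two columns following $j$. Thus \eqref{eq:meanfield} gives
\begin{equation}\label{eq:maxmin}
\sum_ew_e\Big(\max_{j\in e}|m_j|\Big)\Big(1-\min_{j\in e}|m_j|\Big)\le k\ep_1u .
\end{equation}
Next, $\Lambda(z,\dots,z)=k\sum_ew_e\re\chi(x(e))$ is within $\ep_1u$ of $\Lambda(m,z,\dots,z)=\sum_jd_j|m_j|^2$, and $\sum_jd_j=k\sum_ew_e$. Hence
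\begin{equation}\label{eq:phase}
w(S(\chi x))\le C\sum_j(1-|m_j|)+C\ep_1u .
\end{equation}
Let $V=\{j:|m_j|<1/2\}$.

In case (1) we have $|V|\le C_0u$. By (H3a), for small $\dt$ the rows inside $V$ have weight at most $\ep_1u$. Every other row contributes at least $\frac{w_e}{2k}\sum_{j\in e}(1-|m_j|)$ to \eqref{eq:maxmin}. Hence $\sum_j(1-|m_j|)\le C\ep_1u$. Summing \eqref{eq:phase} over $\chi$ gives $w(S(x))\le C\ep_1u<\ep u$, a contradiction.

In case (2), the rows meeting both $V$ and its complement have weight at most $4k\ep_1N$, by \eqref{eq:maxmin}. Given $\ep_2>0$, condition (H3b) shows that $V$ or its complement has at most $\ep_2N$ elements if $\ep_1$ is small. Also $\sum_j|m_j|(1-|m_j|)\le k^2\ep_1N$ by \eqref{eq:maxmin}. So one of $\sum_j|m_j|$ and $\sum_j(1-|m_j|)$ is at most $(\ep_2+2k^2\ep_1)N$. By \eqref{eq:phase}, $\chi x$ is $\ep$-diffuse or $\ep$-sparse when $\ep_1$ and $\ep_2$ are small.
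\end{proof}

\section{Computing the moments: vectors that are neither sparse nor diffuse}\label{Sec3}

\begin{lem}\label{lem:macro}
Fix $0<s\le1$ and $\lambda\ge0$, and let $t$ be as in \eqref{eq:F}. For every test $h$,
$$
\sum_{x\in G^N}F_x(s)e^{\lambda T_h^t(x)}\le e^{\lambda^2N/2+o(N)}.
$$
\end{lem}

\begin{proof}
We have $\mu_j^t(x_j)=(1-\sigma_j+s\sigma_j)/(1+(g-1)s)$. So $F_x(s)=e^{o(N)}\prod_j\mu_j^t(x_j)$ by \eqref{eq:gf} and Lemma \ref{lem:spec}. Use Lemma \ref{lem:profile} to split $G^N$ into $e^{o(N)}$ classes on which all $\mu_j(a)$ vary by at most $\zeta$. Within a class, replace every $\mu_j^t$ by the measure belonging to a fixed member of the class. Since $\mu_j^t\ge(1-t)/g>0$, this changes each summand by a factor at most $e^{C\zeta N}$. The resulting sum, extended to all of $G^N$, is a product over $j$, and Hoeffding's lemma bounds it by $e^{\lambda^2N/2}$. As $\zeta$ is arbitrary, the lemma follows.
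\end{proof}

\begin{prop}\label{prop:macro}
Fix $\ep>0$.
\begin{enumerate}
\item $\bE(\#\Hom(\Gamma_n,G))\le e^{o(N)}$.
\item There are $\beta,c>0$ such that, with probability at least $1-e^{-cN}$, the following holds. For every $x\in G^N$ with $|X\cap S(x)|\le\beta N$ and every nontrivial $\chi$, the vector $\chi x$ is $\ep$-sparse or $\ep$-diffuse.
\item For fixed $0<s\le1$ and nontrivial $\chi$, the sum of $F_x(s)$ over the $x\in G^N$ for which $\chi x$ is not $\ep$-diffuse is at most $e^{-cN}$.
\end{enumerate}
\end{prop}

\begin{proof}
For $\beta\ge0$ and $s>0$ we have $\bP(|X\cap S(x)|\le\beta N)\le s^{-\beta N}e^{gsN}F_x(s)$. Taking $\beta=\lambda=0$ and $s$ arbitrarily small in Lemma \ref{lem:macro} gives (1). Part (3) follows from Lemma \ref{lem:test}(3) and Lemma \ref{lem:macro} with $\lambda=\theta$.

For (2), take $\theta$ and $\cH_N$ from Lemma \ref{lem:test}(2). Since $|T_h^t-T_h^1|\le2(1-t)N$, for small $s$ every offending $x$ has $T_h^t(x)\ge\theta N/2$ for some $h\in\cH_N$. By Lemma \ref{lem:macro} with $\lambda=\theta/2$, the failure probability is at most $s^{-\beta N}\exp(gsN-\theta^2N/8+o(N))$. Choose $s$ small, and then $\beta$ small.
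\end{proof}

Linearity lets us pass from these estimates, which concern noise of linear size, to noise of bounded size.

\begin{prop}\label{prop:amplify}
There is $c>0$ with the following property. Fix $v>0$ and a nontrivial character $\chi$. Let $s=v/R$, and let $\pi_\chi(X)$ be the probability, given $X$, that a $t$-noise has a solution $x$ for which $\chi x$ is $\ep_0$-sparse. Then $\pi_\chi(X)\le e^{-cv}$ with probability $1-o(1)$.
\end{prop}

\begin{proof}
Take $\beta$ from Proposition \ref{prop:macro}(2) with $\ep=\ep_0$, and put $t_0=e^{-\beta/2}$. Let $\Pi(X)$ be the probability, given $X$, that a $t_0$-noise has a solution $x$ for which $\chi x$ is not $\ep_0$-diffuse. By Proposition \ref{prop:macro}(3) and Markov's inequality, with probability $1-o(1)$ we have $\Pi(X)\le e^{-c_1N}$, and the event of Proposition \ref{prop:macro}(2) holds. Here $c_1>0$ does not depend on $v$. Fix such an $X$.

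Let $m$ be the largest integer with $t^m\ge t_0$. Since $t\le1-s$, we have $m\le\beta R/(2v)$. A $t_0$-noise is the sum of $m$ independent $t$-noises and an independent $(t_0/t^m)$-noise. The last summand vanishes with probability at least $t^R\ge e^{-(g+1)v}$. The total number of resampled entries in the first $m$ summands is binomial with mean at most $\beta N/2$, so it exceeds $\beta N$ with probability at most $e^{-\beta N/6}$.

Suppose that this number is at most $\beta N$, and that each of the $m$ noises has a solution whose image under $\chi$ is $\ep_0$-sparse. Add these solutions one at a time. At each step the image of the partial sum is $2\ep_0$-sparse. By \eqref{eq:gap} it is not $\ep_0$-diffuse, so it is again $\ep_0$-sparse by the choice of $X$. It follows that
$$
e^{-(g+1)v}\pi_\chi(X)^m\le\Pi(X)+e^{-\beta N/6}.
$$
Thus $\pi_\chi(X)^m\le e^{-c_2N}$ with $c_2>0$ independent of $v$, and $\pi_\chi(X)\le e^{-2c_2v/\beta}$.
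\end{proof}

\section{Computing the moments: bounding the sum over sparse homomorphisms}\label{Sec4}

In this section $G=\bF_p^\ell$, where $p$ is admissible. Our goal is the following.

\begin{prop}\label{prop:sparse}
There is $\ep>0$ such that the expected number of nonzero $\ep$-sparse elements of $\Hom(\Gamma_n,G)$ tends to $0$.
\end{prop}

The triangular case needs a lemma of M\'esz\'aros \cite{Mes26}, which we prove in the form used here.

\begin{lem}\label{lem:triangle}
In the triangular case, let $J$ be a set of edges and $Y$ a set of triangles such that $B_{Y,J}$ is square and nonsingular over $\bQ$, with connected incidence graph. If $B_{Y,J}\,x=0$ for some $x\in(G\setminus\{0\})^J$, then the graph $J$ has more edges than vertices.
\end{lem}

\begin{proof}
Every triangle of $Y$ has at least two edges in $J$, so the graph $J$ is connected. Suppose it has at most one cycle. Then at most one triangle of $Y$ has three edges in $J$. Each other triangle gives an equation $x_{vw}=x_{vw'}$ for two edges oriented away from their common vertex. These equations define a graph $J^*$ with vertex set $J$. As $p$ is odd, there is an odd function $G\setminus\{0\}\to\{\pm1\}$. Applying it to $x$ gives, on each component of $J^*$, a nonzero rational solution of these equations. Nonsingularity now forces a triangle $abc$ with three edges in $J$ to exist, and forces $J^*$ to be connected.

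Two edges of this triangle, say $ab$ and $ac$, are joined in $J^*$ by a path avoiding the third. The graph $J\setminus\{bc\}$ is a tree. Orient its edges from one color class to the other. Then $x$ is constant along the path, so $x_{ab}=x_{ac}$. The equation of $abc$ gives $x_{bc}=0$, a contradiction.
\end{proof}

\begin{lem}\label{lem:micro}
There are $C,c>0$ such that for every fixed $0<\lambda\le1$, every test $h$ and every $1\le u\le N$,
$$
\sum_{|\supp x|=u}\bP(X\cap S(x)=\emptyset)\,e^{\lambda T_h^1(x)}\le e^{C\lambda^2u}.
$$
If $u\le\log^2N$, the right-hand side may be multiplied by $N^{-c}$.
\end{lem}

\begin{proof}
Put $\gamma=\lambda^4/8$. The constants implied by $O(\cdot)$ below do not depend on $\lambda$.

\textit{Step 1: the heavy columns.}
By Lemma \ref{lem:profile}, split the vectors $x$ into $e^{o(u)}$ classes on which all $\rho_j$ and $\mu_j(a)$ vary by at most $\gamma^2$. It is enough to treat one class. Let $\hat\rho_j,\hat\mu_j$ belong to a fixed member of it, and put $W=\{j:\hat\rho_j>\gamma\}$. Then $|W|\le k\kappa u/\gamma$, and $\rho_j\le2\gamma$ for $j\notin W$. If $u\le\log^2N$, then $W=\emptyset$ by (H1).

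For $x$ in the class, let $U=\supp x$ and $J=U\setminus W$. Let $x^0$ agree with $x$ on $W$ and vanish elsewhere. For $i\in J$, let $x^i$ agree with $x$ at $i$ and vanish elsewhere. Apply Lemma \ref{lem:light} with $\eta=\gamma^2$, and multiply by $e^{\lambda T_h^1(x)}$. The factor belonging to $j\in W$ is at most $q_j(x_j)$, where
$$
q_j(a)=(\hat\mu_j(a)+2\gamma^2)\exp\Big(\lambda h_j(a)-\lambda\sum_{a'}\hat\mu_j(a')h_j(a')+g\gamma^2\Big).
$$
Using $e^y\le1+y+y^2$ for $|y|\le1$ and $h_j(0)=0$, we get $\sum_aq_j(a)\le\exp(\lambda^2\hat\rho_j+O(\gamma^2))$. Hence
\begin{equation}\label{eq:heavy}
\sum_{x^0}\prod_{j\in W}q_j(x_j^0)\le e^{O(\lambda^2)u}.
\end{equation}

For any vector $y$, put $\Theta(y)=\sum_{j\notin W}\sum_{a\ne0}\mu_j^y(a)e^{\lambda h_j(a)}$. For $j\notin W\cup U$ we have $1-\sigma_j+\eta\sigma_j\le\exp(-\mu_j(G\setminus\{0\})+\eta\rho_j)$. For $j\in J$ we have $1\le\exp(-\mu_j(G\setminus\{0\})+2\gamma)$. Also $1+\lambda h_j\ge e^{\lambda h_j}-\lambda^2$. So the factors belonging to $j\notin W$ have product at most
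$$
e^{O(\lambda^2)u-\Theta(x)}\prod_{j\in J}e^{\lambda h_j(x_j)}.
$$
The rows that contain a column of $J$ and another column of $U$ have total weight at most $2\kappa\gamma u$. Every other row contributes equally to $\Theta(x)$ and to
$$
\Theta^*(x)=\Theta(x^0)+\sum_{i\in J}\Theta(x^i).
$$
Thus $\Theta(x)=\Theta^*(x)+O(\gamma u)$. Expand $\det(M)$ by Cauchy--Binet. In view of \eqref{eq:heavy}, it suffices to prove, for each fixed $x^0$, that
\begin{equation}\label{eq:forest}
\sum_{(x,Y)}\det(B_{Y,J})^2\prod_{e\in Y}w_e\prod_{j\in J}\frac{e^{\lambda h_j(x_j)}}{d_j}\;e^{-\Theta^*(x)}\le e^{O(\lambda^2)u},
\end{equation}
with an extra factor $N^{-c}$ when $u\le\log^2N$. Here $x$ runs over the members of the class with the given $x^0$, and $Y$ runs over the subsets of $E\setminus S(x)$ with $|Y|=|J|$ and $\det(B_{Y,J})\ne0$.

\textit{Step 2: an exploration.}
Consider the components of the incidence graph between $Y$ and $J$. Each has equally many rows and columns. A component is \textit{free} if none of its rows meets $\supp x^0$, and \textit{small} if it has at most $\log^2N$ columns.

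We reveal $(x,Y)$ by a sequence of decisions, discovering the columns of $J$ along the way. A column is \textit{old} if it has been discovered or lies in $\supp x^0$. To \textit{inspect} a row is either to reject it, or to accept it as a member of $Y$. On acceptance we reveal the values of $x$ at its undiscovered columns outside $W$, subject to $x(e)=0$. Those with nonzero value are its \textit{new} columns and become discovered. There are at most $g^k$ ways to accept a row. Rows and columns are always taken in fixed orders.
\begin{enumerate}
\item[(i)] Go through the rows meeting $\supp x^0$, and inspect each one that contains no column discovered so far. An accepted row must have a new column.
\item[(ii)] Process the discovered columns one at a time until none is left. To process $i$, inspect every row containing $i$ that has not been accepted.
\item[(iii)] Go through the columns outside $W$. At each undiscovered one, either reject it or declare it the root of a free component. In the latter case reveal its value and whether the component is small, and run (ii) before continuing.
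\end{enumerate}
Give every rejection weight $1$ and every declaration of a root weight $1/(N\log N)$. Put $z=\gamma^{-1/2}$ and $C_1=k^2e^k$. The ways of accepting a row $e$ are of three types.
\begin{enumerate}
\item[A.] There is exactly one new column $j$, and either we are in (i), or we are processing the only old column of $e$. The weight is $w_ee^{\lambda h_j(x_j)}/d_j$.
\item[B.] We are processing $i$, and $e$ has an old column other than $i$. The weight is $C_1zw_e$.
\item[C.] In all remaining cases there are at least two new columns. The weight is $C_1w_e/z$.
\end{enumerate}
While processing a column $i$ of a small free component, call a row \textit{returning} if it contains another discovered column of that component. In the triangular case, call it returning if all its vertices lie on discovered edges of that component. Multiply the weight of every way of accepting a returning row by $\Omega=N^\al/\log^3N$.

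\textit{Step 3: the available weight.}
Follow the decisions that lead to a pair $(x,Y)$ in \eqref{eq:forest}, and add up the weights of all options, other than rejections, that are available along the way. In type A, the new value is the proposal of the row for $x^0$ or for $x^i$. So these options total at most $\Theta^*(x)$, before the factors $\Omega$ are applied. Type B contributes $O(z\gamma u)$, because $\rho_i\le2\gamma$ for $i\in J$. Type C contributes $O(u/z)$, and the roots contribute $o(1)$. By (H1), the returning rows at a column have weight $O(N^{-\al}\log^2N)$, so the factors $\Omega$ add $o(u)$. The total is at most $\Theta^*(x)+O(\lambda^2)u$.

Now make each decision at random, with probability proportional to the weights of the options. Let $\omega(x,Y)$ be the product of the weights of the options that lead to $(x,Y)$. Since $1+y\le e^y$, this outcome has probability at least $\omega(x,Y)\exp(-\Theta^*(x)-O(\lambda^2)u)$. Distinct pairs are distinct outcomes, so
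\begin{equation}\label{eq:kraft}
\sum_{(x,Y)}\omega(x,Y)e^{-\Theta^*(x)}\le e^{O(\lambda^2)u}.
\end{equation}

\textit{Step 4: comparison of the weights.}
Let $n_B$ and $n_C$ count the rows of types B and C in a component. Its rows and columns are equal in number, and each column is a root or is new in exactly one row. Hence $n_C\le n_B$.

Take the type A rows in reverse order of acceptance. Such a row has at most one column of $J$ besides its new column. Add or subtract the new column to clear that entry, and then delete the row and its new column. This preserves the absolute value of the determinant, leaves the earlier type A rows unchanged, and does not increase the $\ell^1$ norm of any row. Therefore the determinant of the component has absolute value at most $k^{n_B+n_C}$.

A small free component has more than $1/\al$ returning rows. To see this, note that the restriction of $x$ is a nowhere zero solution of its equations, so $p$ divides its nonzero determinant. If $p>k^{2/\al}$, this gives $n_B>1/\al$, and its rows of type B are returning. In the triangular case, the root has two vertices and each non-returning row adds one vertex. By Lemma \ref{lem:triangle}, at least three rows are returning.

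By the choice of $C_1$ and the inequality $n_C\le n_B$, the summand in \eqref{eq:forest} is at most $\omega(x,Y)e^{-\Theta^*(x)}$ times one factor for each free component. This factor is $3N\log N$ for a component that is not small. There are at most $u/\log^2N$ of these, so together they give $e^{o(u)}$. For a small component the factor is $3N\log N\cdot\Omega^{-\lfloor1/\al\rfloor-1}\le N^{-c}$. If $u\le\log^2N$, then $W=\emptyset$ and there is at least one small free component. Now \eqref{eq:forest} follows from \eqref{eq:kraft}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sparse}]
Apply (H4) to each of the $\ell$ coordinates. A nonzero $\ep$-sparse homomorphism is then represented by a vector $x$ whose support has size $u$ with $1\le u\le\ell\kappa\,w(S(x))\le\ell\kappa\ep N$. For small $\ep$, Lemma \ref{lem:test}(1), used with $1/(\ell\kappa)$ in place of $\ep$, gives $h\in\cH_u$ with $T_h^1(x)\ge\theta u$. Choose $\lambda$ with $C\lambda\le\theta/2$ in Lemma \ref{lem:micro}. The vectors with support size $u$ contribute at most $2ge^{-\lambda\theta u/2+o(u)}$, with an extra factor $N^{-c}$ for $u\le\log^2N$. The sum over $u$ tends to $0$.
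\end{proof}

\section{Computing the moments: bounding the sum over short relations}\label{Sec5}

We return to a general group $G$ as in Theorem \ref{thm:moment}.

\begin{prop}\label{prop:relations}
There is $\dt>0$ such that $\bE\,\#\{y\in\Rel(X):0<|y|\le\dt N\}\to0$.
\end{prop}

\begin{proof}
Call two rows adjacent if they share a column. Let $Y$ be a connected component of the support of a relation, and put $m=|Y|$. Its rows are independent over $\bQ$ and dependent modulo some prime $p\mid g$. Thus $p$ divides a nonzero $m\times m$ minor, and $p\le k^{m/2}$ by Hadamard's inequality. Moreover, every column met by $Y$ is met at least twice. Let $a_m$ be the sum of $\prod_{e\in Y}w_e$ over all connected sets $Y$ of $m$ rows with these properties. By \eqref{eq:had}, the expectation is at most
$$
\exp\Big(\sum_{1\le m\le\dt N}(gk\kappa^2)^ma_m\Big)-1 .
$$

We encode a connected set of rows by a spanning tree, regarded as a plane tree with some marked vertices, and choose the rows in depth-first order. There are at most $8^m$ marked plane trees. The choices for the root have total weight at most $\kappa N$. Given its parent, the choices for any other row have total weight at most $k\kappa$.

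First suppose $m\le\log^2N$. Mark a row if at least two of its columns occur in earlier rows. In the triangular case, mark it if all its vertices occur in earlier rows, which includes the previous condition. The choices for a marked row have weight $O(m^2N^{-\al})$. Since $Y$ meets at most $km/2$ columns and each unmarked row brings at least $k-1$ new ones, at least $m/4$ rows are marked.

More than $1/\al$ rows are marked. If $p>k^{2/\al}$, this holds because $m>4/\al$. In the triangular case, let $Y$ have $\nu$ vertices. Each lies in at least three triangles, so $m\ge\nu$. Equality would make $Y$ the boundary of a tetrahedron, whose rows are dependent over $\bQ$. So the number $m-\nu+2$ of marked rows is at least $3$. In both cases,
$$
a_m\le NC^m(N^{-\al}\log^4N)^{\max(m/4,\lfloor1/\al\rfloor+1)},
$$
and these $m$ contribute $o(1)$.

Now suppose $m>\log^2N$. Let $V$ be the set of columns met by $Y$. Let $Y_0\subset Y$ be minimal such that the incidence graph on $Y_0\cup V$ is connected, and put $m_1=|Y\setminus Y_0|$. Every row of $Y_0$ is a cut vertex of this graph. Consider its tree of blocks and cut vertices. A leaf block contains only one row, so it is a single edge ending at a column of degree one. That column also lies in a row of $Y\setminus Y_0$. So the tree has at most $km_1$ leaves, and its nodes of degree at least $3$ have total degree at most $3km_1$.

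Since $k\ge3$, a row lying in only two blocks has two columns in one of them. That block either has at least three rows, and hence degree at least $3$, or has exactly two rows, which then share two columns. Therefore all but $3km_1$ rows of $Y_0$ share two columns with another row of $Y_0$. Choose a spanning tree of $Y_0$ containing a spanning forest for this relation. Mark the rows that share two columns with their parent, and let $m_2$ be their number. Then $m-m_1\le3km_1+2m_2$, so $m_1+m_2\ge m/(3k+1)$.

The choices for a marked row have weight $O(N^{-\al})$. Fix $\ep\in(0,1)$. By (H3a), if $\dt$ is small, the choices for $Y\setminus Y_0$ given $Y_0$ have weight at most $(\ep km)^{m_1}/m_1!\le e^m(k\ep)^{m_1}$. Hence $a_m\le NC^m\ep^{m/(3k+1)}$, where $C$ does not depend on $\ep$. For small $\ep$ we get $(gk\kappa^2)^ma_m\le Ne^{-m}$, and the sum over $m>\log^2N$ is $o(1)$.
\end{proof}

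\section{Convergence of the moments}\label{Sec6}

Let $\ep_n\to0$. Let $\cE_n$ be the event that $\chi x$ is $\ep_n$-sparse or $\ep_n$-diffuse for all nontrivial $\chi$ and all $x\in G^N$ with $|X\cap S(x)|\le\sqrt N$. Apply Proposition \ref{prop:macro}(1) to $G\times G$, together with Proposition \ref{prop:macro}(2) and the Cauchy--Schwarz inequality. It follows that we can let $\ep_n$ decrease so slowly that
\begin{equation}\label{eq:good}
\bE\big(\#\Hom(\Gamma_n,G)\,1_{\cE_n^c}\big)\to0 .
\end{equation}
Call $x\in\Hom(L,G)$ \textit{balanced} if $\chi x$ is $\ep_n$-diffuse for every nontrivial $\chi$. Put $\cM_n=\bE(\#\Hom(\Gamma_n,G))$.

\begin{lem}\label{lem:poly}
There are polynomials $P_n$ with nonnegative coefficients such that $P_n(0)$ is the expected number of balanced elements of $\Hom(\Gamma_n,G)$ and, for each fixed $v>0$,
\begin{equation}\label{eq:poly}
\sum_{x\text{ balanced}}F_x(v/R)=(1+o(1))P_n(v).
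\end{equation}
With $\dt$ as in Proposition \ref{prop:relations}, they satisfy
\begin{equation}\label{eq:upper}
P_n(0)\le P_n(v)\le(1+o(1))(1+e^{-\dt v}\cM_n).
\end{equation}
\end{lem}

\begin{proof}
For balanced $x$, Fourier inversion gives $\sum_j|\mu_j(x_j)-1/g|=o(N)$. Apply Lemma \ref{lem:spec} to $\psi(\lambda)=\lambda^2-2(1-1/g)\lambda$, and recall that $R=N-o(N)$. This gives $\sum_i(\lambda_i-1+1/g)^2=o(N)$. So there is a set $I_x$ of $o(N)$ indices outside which $\lambda_i/(1-\lambda_i)=g-1+o(1)$, uniformly in $x$ and $i$. Define
$$
P_n(v)=\sum_{x\text{ balanced}}\ \prod_{i\notin I_x}(1-\lambda_i)\prod_{i\in I_x}\Big(1-\lambda_i+\frac{v\lambda_i}R\Big).
$$
The value at $0$ is as claimed, by \eqref{eq:gf}. For $s=v/R$, the product $\prod_{i\notin I_x}(1+s\lambda_i/(1-\lambda_i))$ and the denominator $(1+(g-1)s)^R$ both equal $(1+o(1))e^{(g-1)v}$. This proves \eqref{eq:poly}. In Lemma \ref{lem:mac}, the relation $y=0$ contributes $1$, and the other relations with $|y|\le\dt N$ contribute $o(1)$. The rest contribute at most $t^{\dt N}\cM_n\le e^{-\dt v}\cM_n$. This proves \eqref{eq:upper}.
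\end{proof}

\begin{lem}\label{lem:bounded}
We have $\cM_n=O(1)$, and $\#\Hom(\Gamma_n,G)$ is uniformly integrable.
\end{lem}

\begin{proof}
First let $G=\bF_p^\ell$ and $V=\Hom(\Gamma_n,\bF_p)$. On $\cE_n$, the $\ep_n$-sparse elements of $V$ form a subspace $V_0$, by \eqref{eq:gap}. Every $\ell$-tuple in $V$ that is linearly independent modulo $V_0$ is balanced. If $\dim(V/V_0)\ge\ell$, such tuples make up at least a quarter of $V^\ell$. Otherwise $|V|^\ell\le p^{\ell^2}|V_0|^\ell$. The elements of $V_0^\ell$ are $\ell\ep_n$-sparse, so Proposition \ref{prop:sparse} and \eqref{eq:good} give
$$
\cM_n\le4P_n(0)+p^{\ell^2}+o(1).
$$
Insert \eqref{eq:upper} with $e^{-\dt v}=1/10$. This yields $\cM_n=O(1)$.

Thus all moments of $\#\Hom(\Gamma_n,\bF_p)$ are bounded for every admissible $p$. For general $G$ with $g=\prod_pp^{\ell_p}$, a composition series gives $\#\Hom(\Gamma_n,G)\le\prod_p\#\Hom(\Gamma_n,\bF_p)^{\ell_p}$. By H\"older's inequality, $\#\Hom(\Gamma_n,G)$ has a bounded second moment.
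\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:moment}]
The polynomial $P_n$ is increasing on $[0,\infty)$. So \eqref{eq:upper} and Lemma \ref{lem:bounded} give $\limsup_nP_n(v)\le1+Ce^{-\dt v'}$ for all $v'\ge v$. Hence $\limsup_nP_n(v)\le1$ for every $v\ge0$. By convexity,
$$
0\le P_n(v)-P_n(0)\le\frac v{v'}P_n(v')\qquad(v'\ge v>0).
$$
Letting $n\to\infty$ and then $v'\to\infty$, we obtain
\begin{equation}\label{eq:constant}
P_n(v)-P_n(0)\to0\qquad\text{for every fixed }v.
\end{equation}

For the lower bound, let $s=v/R$ and let $\xi$ be a $t$-noise. By Lemma \ref{lem:mac}, the expected number of solutions of $\xi$ in $\Hom(L,G)$ is at least $1$. The number of solutions never exceeds $\#\Hom(\Gamma_n,G)$. With probability $1-o(1)$, the event $\cE_n$ holds and $\xi$ has at most $\sqrt N$ nonzero entries. In that case, for every solution $x$ that is not balanced, some $\chi x$ is $\ep_n$-sparse, and hence $\ep_0$-sparse. By Proposition \ref{prop:amplify} and Lemma \ref{lem:bounded}, the expected number of such solutions is at most $Ce^{-cv}+o(1)$, with $C,c$ independent of $v$. So \eqref{eq:poly} gives $\liminf_nP_n(v)\ge1-Ce^{-cv}$. Together with \eqref{eq:constant} and the upper bound, this shows that $P_n(0)\to1$.

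It remains to compare balanced homomorphisms with surjections. A balanced $x$ is surjective, because $|m_j|=1$ for all $j$ when $\chi x$ is trivial on $L$. Conversely, suppose that $\cE_n$ holds and some $x\in\Sur(\Gamma_n,G)$ is not balanced. Then some $\chi x$ is a nonzero $\ep_n$-sparse homomorphism. A suitable multiple of it is a nonzero $\ep_n$-sparse element of $\Hom(\Gamma_n,\bF_p)$ for some $p\mid g$. By Proposition \ref{prop:sparse} this has probability $o(1)$. Uniform integrability now gives
\[
\bE(\#\Sur(\Gamma_n,G))=P_n(0)+o(1)=1+o(1).\qedhere
\]
\end{proof}

\section{The limiting distribution for simplicial complexes}\label{Sec7}

Let $B$ be the coboundary matrix of $\Delta_n$, with rows indexed by the $r$-faces and columns by the $(r-1)$-faces. Thus $k=r+1$. Give all rows the same weight. There is an exact sequence
$$
0\to L/L_X\to H_{r-1}(T)\to H_{r-1}(\Delta_n)\to0,
$$
where $T$ is the subcomplex with $r$-faces $X$. If $H^{r-1}(\Delta_n,\bF_p)=0$, then $H_{r-1}(\Delta_n)$ is finite of order prime to $p$. In that case $T$ is distributed as $T(\Delta_n)$, the groups $H_{r-1}(T)$ and $\Gamma_n$ have the same $p$-Sylow subgroup, and $\Z^N/L$ has no $p$-torsion. So we only have to check the hypotheses of Theorem \ref{thm:matrix}, possibly with a larger $\kappa$.

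Give the faces of each dimension the probability measure $\pi$ obtained by choosing a uniform top face and then a uniform face of it, and do the same in each link. A complex is a \textit{$\lambda$-local expander} if the walks on the weighted graphs of the complex and of all its links of positive dimension have second largest eigenvalue at most $\lambda$.

\begin{lem}\label{lem:smallset}
For $r\ge1$ and $\ep>0$ there is $\dt>0$ with the following property. If $V$ is a set of $(r-1)$-faces in an $r$-dimensional $\dt$-local expander and $\pi(V)\le\dt$, then the $r$-faces with all their facets in $V$ have measure at most $\ep\pi(V)$.
\end{lem}

\begin{proof}
By the eigenvalue bound, the edges inside a vertex set $A$ have measure at most $\pi(A)(\pi(A)+\dt)$. This proves the case $r=1$. For $r\ge2$, let $\dt'$ be the constant for $r-1$ and $\ep'=\ep/(2r+2)$. For a vertex $v$, let $\pi_v$ be the measure of $\{\tau\setminus\{v\}:v\in\tau\in V\}$ in the link of $v$. The mean of $\pi_v$ is $\pi(V)$, so $A=\{v:\pi_v>\dt'\}$ satisfies $\pi(A)\le\pi(V)/\dt'$. By induction, the $r$-faces in question that have a vertex outside $A$ have measure at most $(r+1)\ep'\pi(V)$. Those inside $A$ have measure at most $\pi(A)(\pi(A)+\dt)$, which is at most $\ep\pi(V)/2$ for small $\dt$.
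\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hdx}]
Take $w_e=1/D$. Two $(r-1)$-faces lie in at most one common $r$-face, so assumption (1) gives (H1). Assumption (3) gives $H^{r-1}(\Delta_n,\bF_p)=0$ and (H4), and assumption (4) is (H5).

We use three known consequences of assumption (2). By Oppenheim's theorem \cite{Opp18}, $\Delta_n$ is an $o(1)$-local expander. With Lemma \ref{lem:smallset}, this gives (H3a). By Garland's inequality \cite{Gar73,Opp18}, the nonzero eigenvalues of the normalized upper Laplacian $Q$ are at least $1-o(1)$. This gives (H2). Finally, consider the walk that moves from an $(r-1)$-face to a uniform $r$-face containing it, and then to a uniform facet of that face. Kaufman and Oppenheim \cite{KO20} showed that its second largest eigenvalue is at most $\frac r{r+1}+o(1)$. Applying this bound to the indicator function of $V$ gives (H3b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:building}]
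Every $(r-1)$-face lies in $q+1$ top faces, and $N=O(q^{\binom{r+2}2})$. So assumption (1) of Theorem \ref{thm:hdx} holds with $1/\al=\binom{r+2}2$. All links of positive dimension are connected. The one-dimensional links are complete bipartite graphs or incidence graphs of projective planes, with second eigenvalue at most $\sqrt q/(q+1)$. This gives (2). Kaufman and Mass \cite[Theorem 4.1]{KM18} proved that spherical buildings are coboundary expanders over every ring, with a constant depending only on the dimension. This gives (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dirac}]
Take $w_e=(r+1)/(rn)$ and $\al=1/r$. Then (H1) and (H5) hold. We compare $\Delta_n$ with the complete $r$-complex. Every $(r-1)$-face lies in at most $(\frac1{r+1}-\ep)n$ missing $r$-faces. Condition (H3a) is inherited from the complete complex, to which Lemma \ref{lem:smallset} applies.

In the complete complex, $\sum_ef(e)^2=n\|f\|^2$ for every real cochain $f$ orthogonal to the coboundaries \cite{Kal83}. Since $f(e)^2\le(r+1)\sum_{j\in e}f_j^2$, the missing faces account for at most $(1-(r+1)\ep)n\|f\|^2$. This proves (H2).

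The Laplacian of the Johnson graph on the $r$-subsets of an $n$-set has spectral gap $n$. So in the complete complex, $\sum_e\sum_{\{i,j\}\subset e}(f_i-f_j)^2\ge n\|f\|^2$ whenever $f$ has mean zero. Here $i$ and $j$ run over the facets of $e$. The missing faces again account for at most $(1-(r+1)\ep)n\|f\|^2$. Taking $f=1_V-|V|/N$ proves (H3b).

Finally, let $x$ be an $\bF_p$-cochain at distance $u$ from the coboundaries. We may assume that its support has size $u$. By Meshulam and Wallach \cite[Proposition 2.1]{MW09}, its coboundary in the complete complex is nonzero on at least $nu/(r+1)$ faces. At most $(\frac1{r+1}-\ep)nu$ of them are missing, so $|S(x)|\ge\ep nu$. This gives $H^{r-1}(\Delta_n,\bF_p)=0$ and (H4).
\end{proof}

\begin{thebibliography}{999999}

\bibitem{CD16}
S. Chatterjee and A. Dembo, Nonlinear large deviations, Adv. Math. 299 (2016), 396--450.

\bibitem{Gar73}
H. Garland, $p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups, Ann. of Math. 97 (1973), 375--423.

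\bibitem{Jun26}
J. Jung, Cohen--Lenstra statistics for determinantal $2$-hypertrees, arXiv:2612.16909.

\bibitem{KN22}
M. Kahle and A. Newman, Topology and geometry of random $2$-dimensional hypertrees, Discrete Comput. Geom. 67 (2022), 1229--1244.

\bibitem{Kal83}
G. Kalai, Enumeration of $\bQ$-acyclic simplicial complexes, Israel J. Math. 45 (1983), 337--351.

\bibitem{KM18}
T. Kaufman and D. Mass, Good distance lattices from high dimensional expanders, arXiv:1803.02849.

\bibitem{KO20}
T. Kaufman and I. Oppenheim, High order random walks: beyond spectral gap, Combinatorica 40 (2020), 245--281.

\bibitem{LY25}
J. Lee and M. Yu, Distribution of the cokernels of determinantal row-sparse matrices, arXiv:2505.11700.

\bibitem{Lyo09}
R. Lyons, Random complexes and $\ell^2$-Betti numbers, J. Topol. Anal. 1 (2009), 153--175.

\bibitem{MW09}
R. Meshulam and N. Wallach, Homological connectivity of random $k$-dimensional complexes, Random Structures Algorithms 34 (2009), 408--417.

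\bibitem{Mes23}
A. M\'esz\'aros, Cohen--Lenstra distribution for sparse matrices with determinantal biasing, Int. Math. Res. Not. (2025), no. 3, rnae292.

\bibitem{Mes24}
A. M\'esz\'aros, The $2$-torsion of determinantal hypertrees is not Cohen--Lenstra, arXiv:2404.02308.

\bibitem{Mes25}
A. M\'esz\'aros, Using dense graph limit theory to count cocycles of random simplicial complexes, arXiv:2509.06559.

\bibitem{Mes26}
A. M\'esz\'aros, Cocycles of determinantal hypertrees with small support, arXiv:2608.22255.

\bibitem{MP26}
A. M\'esz\'aros and Y. Peled, Product approximations for uniform spanning trees and determinantal processes, arXiv:2610.11554.

\bibitem{NP25}
A. Nachmias and Y. Peled, Local limits of determinantal processes, preprint, 2025.

\bibitem{Opp18}
I. Oppenheim, Local spectral expansion approach to high dimensional expanders part I: Descent of spectral gaps, Discrete Comput. Geom. 59 (2018), 293--330.

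\bibitem{Woo19}
M. M. Wood, Random integral matrices and the Cohen--Lenstra heuristics, Amer. J. Math. 141 (2019), 383--398.

\end{thebibliography}
\end{document}
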